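\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eo}{{\bf e}_0}
\newcommand{\trans}{\mathsf{t}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\On}{O}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Axial symmetry of Landau-de Gennes minimizers]{Axial symmetry of Landau-de Gennes minimizers\\ in flat nematic droplets}
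\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider global minimizers of the Landau-de Gennes energy, with homeotropic boundary condition, in three-dimensional droplets shaped like a pancake. No symmetry is imposed on the competitors. We prove that, once the droplet is wide enough, every minimizer is axially symmetric, has no isotropic point, and carries exactly one disclination line, which is a circle of index $+1/2$. The result holds under the Lyuksyutov constraint for every biaxial coherence length, which answers a question of Dipasquale, Millot and Pisante. It also holds for the unconstrained energy, for all material constants in the nematic range. In contrast, the reflection symmetry across the midplane can be broken. The main tool is a rearrangement of two-dimensional $Q$-tensor fields which keeps the eigenvalues, makes one eigenvector constant, and decreases the gradient pointwise.
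\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

When a nematic liquid crystal fills a droplet and is aligned with the normal at the surface, topology forces a defect to appear. Studies of the Landau-de Gennes (LdG) model in the physics literature \cite{PT,KVZ,GaMk} have long indicated that the ground state is often a \emph{biaxial torus}. This is an axially symmetric configuration with no isotropic point, whose only defect is a circular disclination line. In most of these studies, and in most rigorous works on the subject, axial symmetry is postulated. In this article we deduce it from energy minimality, together with the uniqueness of the disclination line, for sufficiently flat droplets and for a bulk potential of any given strength.

We adopt the notation of Dipasquale, Millot and Pisante \cite{DMP1,DMP2,DMP3}. Let $\cS_0$ be the space of real symmetric traceless $3\times3$ matrices with the Frobenius product, and let $\bbS^4$ be its unit sphere. The eigenvalues of $Q\in\cS_0$ are denoted by $\mu_1\geq\mu_2\geq\mu_3$. If $\mu_1$ is simple, its eigenline is the \emph{director}. For $Q\neq0$, the \emph{signed biaxiality}
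\[
\widetilde\beta(Q):=\sqrt6\,\frac{\tr(Q^3)}{|Q|^3}\in[-1,1]
\]
equals $-1$ exactly when $\mu_1=\mu_2$, that is, when the director is undefined. It equals $1$ on the positive multiples of the tensors
\[
\Pi(n):=\sqrt{\tfrac32}\Big(n\otimes n-\tfrac13{\rm Id}\Big),\qquad n\in\bbS^2 .
\]
We set $\mathcal Q_{\min}:=\Pi(\bbS^2)$ and $\eo:=\Pi(e_3)$. For $\lambda\geq0$, the energy of a map $Q\in W^{1,2}(\Omega;\cN)$ is
\begin{equation}\label{energy}
\cE_\lambda(Q):=\int_\Omega\frac12|\nabla Q|^2+\lambda F(Q)\,dx .
\end{equation}
Two versions of the model are treated at the same time.
\begin{itemize}
\item[(C)] \emph{Lyuksyutov constraint.} Here $\cN=\bbS^4$ and $F=\frac1{3\sqrt6}(1-\widetilde\beta)$. We set $M:=1$.
\item[(U)] \emph{Unconstrained model.} Here $\cN=\cS_0$, and $F:\cS_0\to[0,\infty)$ is any real analytic function such that $F(RQR^\trans)=F(Q)$ for all $R\in\On(3)$, $F(\eo)=0$, and $\nabla F(Q):Q\geq0$ whenever $|Q|\geq M$, for some $M\geq1$.
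\end{itemize}
Case (U) contains the classical potential $f(Q)=\frac A2|Q|^2-\frac B3\tr(Q^3)+\frac C4|Q|^4$ for all $B,C>0$ and $A\leq B^2/(27C)$, hence for all temperatures up to the nematic-isotropic transition. One takes $F(Q)=f(\sqrt{2/3}\,s_+Q)-\min f$, with $s_+=(B+\sqrt{B^2-24AC})/(4C)$.

The droplets are described by their cross-section. Given $h>0$, a \emph{rim profile} is a convex open set $\Sigma\subset(-\infty,0)\times(-h,h)$, with boundary of class $C^{3,1}$, which contains $(-\infty,-s_0)\times(-h,h)$ for some $s_0>0$. For $\ell\geq s_0+1$ we set
\[
\Omega_\ell:=\big\{x=(x',x_3)\in\R^2\times\R:\ (|x'|-\ell,x_3)\in\Sigma\big\}.
\]
If $\Sigma$ is the union of all the translates of $\{s^4+z^4<\rho^4\}$ contained in the half strip, then $\Omega_\ell$ is the smoothed cylinder $\mathfrak C^h_{\ell,\rho}$ of \cite{DMP3}. With $\vec n$ the outer unit normal, the admissible class for the \emph{homeotropic} boundary condition is
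\[
\cA(\Omega_\ell):=\big\{Q\in W^{1,2}(\Omega_\ell;\cN):\ Q=\Pi(\vec n)\text{ on }\partial\Omega_\ell\big\}.
\]
We identify $\On(2)$ with the group of orthogonal matrices fixing $e_3$, and $\bbS^1$ with its subgroup of rotations.

Let us review what is known about the symmetry of minimizers. In case (C), global minimizers are smooth and their biaxiality regions are linked \cite{DMP1}. Minimizers \emph{among $\bbS^1$-equivariant maps} are either smooth, and then of torus type, or singular \cite{DMP2}. The number of disclination rings of a torus solution is left open in \cite{DMP2}. Ring solutions in a ball were also constructed by Yu \cite{Yu} and by Tai and Yu \cite{TaYu}, under axial and mirror symmetry. For the cylinders $\mathfrak C^h_{\ell,\rho}$, it is proved in \cite[Theorems 1.3--1.5]{DMP3} that equivariant minimizers are singular when the cylinder is long and thin, and smooth when $\ell$ is large. As a consequence, global minimizers are \emph{not} equivariant in long thin cylinders. They even fail to be equivariant for some radii at which all the equivariant minimizers are smooth \cite[Section 6.4]{DMP3}. The authors then ask whether global minimizers become equivariant for large $\ell$.

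Very recently, Di Fratta, Slastikov and Zarnescu \cite{DSZ} proved that global minimizers in a ball are axially symmetric in case (C) with $\lambda=0$, that is, for the Dirichlet integral. Their proof is computer-assisted, and they raise the problem of the full LdG energy \cite[Remark 2]{DSZ}.

Our main result answers the question of \cite{DMP3} affirmatively for every $\lambda$. For flat droplets, it also settles the problem raised in \cite{DSZ} and the uniqueness of the ring.

\begin{theorem}\label{thm:main}
Let $\Sigma$ be a rim profile, let $F$ be as in {\rm(C)} or {\rm(U)}, and let $\Lambda>0$. There exist $\ell_*>0$ and $d>0$ such that, for $\lambda\in[0,\Lambda]$ and $\ell\geq\ell_*$, every minimizer $Q$ of $\cE_\lambda$ over $\cA(\Omega_\ell)$ has the following properties.
\begin{enumerate}
\item[(i)] (Axial Symmetry) $Q(Rx)=RQ(x)R^\trans$ for every $x\in\Omega_\ell$ and $R\in\On(2)$.
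\item[(ii)] (Single Disclination Ring) $Q$ does not vanish, and the set $\{\widetilde\beta\circ Q=-1\}$ is one horizontal circle $\Gamma\subset\Omega_\ell$, centered on the vertical axis, of radius larger than $\ell-d$. Outside $\Gamma$ the director lies in the meridian planes, and it has index $+1/2$ around $\Gamma$.
\item[(iii)] (Torus Structure) $\widetilde\beta\circ Q=1$ on $\partial\Omega_\ell$ and on the vertical axis. For $t>-1$ close enough to $-1$, the sets $\{\widetilde\beta\circ Q\leq t\}$ are solid tori of revolution with core $\Gamma$.
\end{enumerate}
\end{theorem}

In particular, the torus solutions of \cite[Theorem 1.4]{DMP3} are global minimizers, and each of them has a single ring. In case (U), the theorem shows that the ground state of a wide droplet does not melt anywhere, even at the transition temperature. We are not aware of an earlier proof that a three-dimensional global minimizer is a biaxial torus for a bulk term of arbitrary strength. The theorem has two limitations. It does not cover the ball, and the threshold $\ell_*$ comes from a compactness argument, so it is not explicit.

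A smoothed cylinder is also invariant under the reflection $x_3\mapsto-x_3$. Our second result shows that the group $\On(2)$ in Theorem \ref{thm:main} cannot be enlarged to include this reflection.

\begin{theorem}\label{thm:mirror}
Let $h>0$, and let $F$ be as in {\rm(C)} or {\rm(U)}, with $F>0$ on $\cN\setminus\mathcal Q_{\min}$. If $\rho>0$ is small enough and $\lambda=\rho^{-2}$, then for all large $\ell$ the ring of every minimizer of $\cE_\lambda$ over $\cA(\mathfrak C^h_{\ell,\rho})$ lies in $\{|x_3|>h/2\}$. Hence no minimizer is symmetric with respect to $\{x_3=0\}$, and there are at least two minimizers.
\end{theorem}

Thus Theorem \ref{thm:main} cannot be obtained from a uniqueness property. Its proof rests on the analysis of the two-dimensional problem that appears near the rim as $\ell\to\infty$. Write $(s,z)$ for the points of $\Sigma$, and $(\sin\theta,\cos\theta)$ for the outer normal. When $\partial\Sigma$ is travelled clockwise, from the top side to the bottom side, $\theta$ is nondecreasing from $0$ to $\pi$. We set $g:=\Pi(\sin\theta\,e_1+\cos\theta\,e_3)$ on $\partial\Sigma$, and
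\begin{gather*}
\cA_g:=\big\{V:\Sigma\to\cN:\ V-\eo\in W^{1,2}(\Sigma;\cS_0),\ V=g\text{ on }\partial\Sigma\big\},\\
G_\lambda(V):=\frac12|\nabla V|^2+\lambda F(V),\qquad E_\lambda(V):=\int_\Sigma G_\lambda(V)\,ds\,dz .
\end{gather*}

\begin{theorem}\label{thm:2d}
Let $\lambda\geq0$, and let $V$ minimize $E_\lambda$ over $\cA_g$. Then:
\begin{enumerate}
\item[(i)] $V$ does not vanish, and $e_2$ is everywhere an eigenvector of $V$ for its smallest eigenvalue;
\item[(ii)] the two largest eigenvalues of $V$ coincide at exactly one point;
\item[(iii)] the second variation of $E_\lambda$ at $V$ is coercive on the variations of the form $e_2\otimes\eta+\eta\otimes e_2$ with $\eta\perp e_2$.
\end{enumerate}
\end{theorem}

The existence of a constant eigenvector is often an assumption in two-dimensional works, as in \cite{BPP}. It can fail for boundary data of integer degree \cite{INSZ}. Here it comes from a rearrangement (Proposition \ref{prop:rearr}) which replaces an arbitrary field by one having the eigenvector $e_2$, the same eigenvalues, and a pointwise smaller gradient. This is the main new ingredient of the paper, and it explains why the form of $F$ plays almost no role. The difficulty is that the director of an arbitrary field may have many defects and cannot be oriented. We select one defect by an uncrossing argument, of the kind used for minimum odd cuts in graphs \cite{PR}. The new director is then built from a distance function. Claim (ii) combines the rearrangement with a nodal domain argument in the spirit of Bauman, Carlson and Phillips \cite{BCP}.

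To pass to three dimensions, we show that every meridian section of a minimizer is $C^1$-close to \emph{some} two-dimensional minimizer. We then compare the minimizer with the equivariant maps generated by its own sections. Comparisons with symmetrized maps are classical, see \cite{SS}, and a frame rotating with the azimuthal angle is also used in \cite[Theorem B]{DSZ}. In this frame the energy contains a term of indefinite sign, which is absorbed thanks to Theorem \ref{thm:2d}(iii). Near the axis, where the frame is singular, we prove that the asymmetry is exponentially smaller than its global size. The two-dimensional minimizer is never required to be unique, or nondegenerate in the remaining directions.

\section{Planar tensors, rotating frame, and regularity}

We set $\iota:=1$ in case (C) and $\iota:=0$ in case (U). In case (C), $F$ is regarded as a $0$-homogeneous function on $\cS_0\setminus\{0\}$. In both cases the Euler-Lagrange equation reads
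\begin{equation}\label{EL}
\Delta Q=\lambda\nabla F(Q)-\iota|\nabla Q|^2Q .
\end{equation}
Moreover $\nabla F(\eo)=0$ and $D^2F(\eo)\geq0$, because $F\geq0=F(\eo)$. By invariance, $\nabla F(Q)$ commutes with every orthogonal matrix which commutes with $Q$.

\subsection{Planar tensors}
We call $A\in\cS_0$ \emph{planar} if $e_2$ is an eigenvector of $A$. Planar tensors form a subspace $\cP$, whose orthogonal complement is $\cP^\perp=\{e_2\otimes\eta+\eta\otimes e_2:\eta\perp e_2\}$. Conjugation by ${\rm diag}(1,-1,1)$ acts as $+1$ on $\cP$ and as $-1$ on $\cP^\perp$. We identify $\cP$ isometrically with $\R\oplus\C$, writing $A\simeq(q,Z)$ if
\[
A=-q\,\Pi(e_2)+\frac{{\rm Re}\,Z}{\sqrt2}(e_3\otimes e_3-e_1\otimes e_1)+\frac{{\rm Im}\,Z}{\sqrt2}(e_1\otimes e_3+e_3\otimes e_1).
\]
The eigenvalues of $A$ are
\begin{equation}\label{eigen}
\frac q{\sqrt6}+\frac{|Z|}{\sqrt2},\qquad\frac q{\sqrt6}-\frac{|Z|}{\sqrt2},\qquad-\frac{2q}{\sqrt6}.
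\end{equation}
The last one has the eigenvector $e_2$. If $Z=|Z|e^{2i\vartheta}$, the first one has the eigenvector $\sin\vartheta\,e_1+\cos\vartheta\,e_3$. In particular, $g\simeq(\frac12,\frac{\sqrt3}2e^{2i\theta})$.

Every element of $\cN$ close to $\cP$ can be written in a unique way as
\[
\Psi(A,b):=\sqrt{1-\iota|b|^2}\,A+b,\qquad A\in\cN\cap\cP,\quad b\in\cP^\perp .
\]
For Lipschitz maps $A$ and $b$ we have
\begin{equation}\label{gradPsi}
|\nabla\Psi(A,b)|^2=|\nabla A|^2+|\nabla b|^2-\iota|\nabla A|^2|b|^2+\big|\nabla\sqrt{1-\iota|b|^2}\big|^2 .
\end{equation}
The function $F(\Psi(A,b))$ is even in $b$. Hence, locally uniformly in $A$,
\begin{equation}\label{FPsi}
F(\Psi(A,b))=F(A)+\tfrac12\cH_A(b,b)+O(|b|^4),
\end{equation}
where $\cH_A$ is a symmetric bilinear form on $\cP^\perp$, analytic in $A$, and $\cH_{\eo}\geq0$.

\subsection{The rotating frame}
Let $(r,\phi,z)$ be cylindrical coordinates, and let $R_\phi\in\bbS^1$ be the rotation of angle $\phi$. Throughout the paper we write
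\[
r=\ell+s,\qquad\Sigma_\ell:=\Sigma\cap\{s>-\ell\}.
\]
To a map $Q$ on $\Omega_\ell$ we associate
\begin{equation}\label{frame}
U(s,z,\phi):=R_\phi^\trans\,Q\big(R_\phi(r,0,z)\big)R_\phi,\qquad(s,z)\in\Sigma_\ell .
\end{equation}
The maps $U(\cdot,\phi)$ are the \emph{meridian sections} of $Q$. The homeotropic condition becomes $U=g$ on $\partial\Sigma$. If $V$ is a map on $\Sigma_\ell$, its \emph{equivariant extension} is the map $Q$ whose sections are all equal to $V$.

Let $JA:=\frac d{d\phi}R_\phi AR_\phi^\trans|_{\phi=0}$. The operator $J$ is skew-symmetric on $\cS_0$, with $J\eo=0$ and $|JA|\leq2|A|$. It maps $\cP$ into $\cP^\perp$ and $\cP^\perp$ into $\cP$. Denoting $\partial_\phi$ by a dot, and taking the gradient in $G_\lambda$ with respect to $(s,z)$, we have
\begin{equation}\label{energyframe}
\cE_\lambda(Q)=\int_0^{2\pi}\!\!\int_{\Sigma_\ell}\Big(G_\lambda(U)+\frac{|\dot U+JU|^2}{2r^2}\Big)\,r\,ds\,dz\,d\phi .
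\end{equation}

\begin{lemma}\label{lem:azim}
Let $U=\Psi(A,b)$ be a Lipschitz, $2\pi$-periodic function of $\phi$. Then
\[
\int_0^{2\pi}|\dot U+JU|^2\,d\phi\geq\int_0^{2\pi}\Big(|JA|^2+\frac12|\dot U|^2-32|b|^2\Big)\,d\phi .
\]
\end{lemma}

\begin{proof}
Write $U=a+b$ with $a\in\cP$. An integration by parts gives $\int\dot b:Ja=\int\dot a:Jb$. Therefore
\[
\int_0^{2\pi}|\dot U+JU|^2\,d\phi=\int_0^{2\pi}\big(|\dot U|^2+|Ja|^2+|Jb|^2+4\,\dot a:Jb\big)\,d\phi .
\]
It remains to use $4|\dot a||Jb|\leq\frac12|\dot U|^2+8|Jb|^2$, $|Jb|^2\leq4|b|^2$, and $|Ja|^2=(1-\iota|b|^2)|JA|^2\geq|JA|^2-4|b|^2$.
\end{proof}

The group $\On(2)$ acts on maps by $(R\cdot Q)(x):=RQ(R^\trans x)R^\trans$, and it preserves $\cA(\Omega_\ell)$ and $\cE_\lambda$. We denote by $\widehat Q$ the average of $R\cdot Q$ over $\On(2)$. The operator $Q\mapsto\widehat Q$ is the orthogonal projection of $L^2(\Omega_\ell;\cS_0)$ onto the $\On(2)$-equivariant maps. In the rotating frame, it replaces $U=a+b$ by the mean value of the planar part $a$ with respect to $\phi$. By Wirtinger's inequality,
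\begin{equation}\label{wirtinger}
\|Q-\widehat Q\|^2_{L^2(\Omega_\ell)}\leq\int_0^{2\pi}\!\!\int_{\Sigma_\ell}\big(|\dot U|^2+|b|^2\big)\,r\,ds\,dz\,d\phi .
\end{equation}

\subsection{Regularity theory}
Since $\cN$ is simply connected, $\cA_g$ contains a Lipschitz map $V_0$ equal to $\eo$ for $s\leq-s_0-1$. Applying Poincar\'e's inequality to $V-V_0$ on vertical segments, we get
\begin{equation}\label{poincare}
\|V-\eo\|_{L^2(\Sigma)}\leq C\big(1+\|\nabla V\|_{L^2(\Sigma)}\big)
\end{equation}
for every $V$ with trace $g$. Minimizers over $\cA_g$ and over $\cA(\Omega_\ell)$ exist by the direct method. They take values in $\{|Q|\leq M\}$. Indeed, in case (U), the radial truncation at the level $M$ does not increase the potential, and it strictly decreases the Dirichlet integral unless it leaves the map unchanged.

\begin{proposition}\label{prop:reg}
Let $\Lambda>0$ and $\lambda\in[0,\Lambda]$.
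\begin{enumerate}
\item[(i)] A minimizer of $\cE_\lambda$ over $\cA(\Omega_\ell)$ belongs to $C^1(\overline{\Omega_\ell})\cap C^\omega(\Omega_\ell)$ and solves \eqref{EL}.
\item[(ii)] There exist $\varepsilon_0,\varrho_0,\kappa_0>0$, depending only on $\Sigma$, $F$ and $\Lambda$, with the following property. Let $\mathcal O=\Omega_\ell$ with the homeotropic datum, or $\mathcal O=\Sigma\times\R$ with the datum $g$. Let $Q$ take these boundary values, satisfy $|Q|\leq M$, and minimize $\cE_\lambda$ on bounded subsets of $\mathcal O$. If $x_0\in\overline{\mathcal O}$, $\varrho\leq\varrho_0$, and
\[
\frac1\varrho\int_{\mathcal O\cap B_\varrho(x_0)}|\nabla Q|^2\,dx\leq\varepsilon_0,
\]
then $Q$ is real analytic in $\mathcal O\cap B_{\kappa_0\varrho}(x_0)$. Moreover, its $C^{1,1/2}$ norm on this set is bounded in terms of $\varrho$, $\Sigma$, $F$ and $\Lambda$ only.
\end{enumerate}
\end{proposition}

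In case (U) the right-hand side of \eqref{EL} is bounded, and both claims follow from linear elliptic estimates and \cite[Chapter 6]{Morrey}. In case (C), claim (i) is \cite[Theorem 1.1]{DMP1}, see \cite{SU2,SU3} for $\lambda=0$. Claim (ii) is the interior and boundary $\varepsilon$-regularity theorem of Schoen and Uhlenbeck \cite{SU1,SU2}, which allows lower order terms, followed by the usual bootstrap. See \cite[Section 2]{DMP1} for the functional \eqref{energy}. The constants depend on the domain and on the datum only through bounds on the boundary charts and on the derivatives of the datum, and these bounds are uniform in $\ell$.

A minimizer $V$ of $E_\lambda$ over $\cA_g$, regarded as a map on $\Sigma\times\R$, is minimizing on bounded sets, as one sees by comparing slice by slice. Its scaled energy on small balls is uniformly small, because $|\nabla V|^2\in L^1(\Sigma)$. Thus $V$ is analytic in $\Sigma$ and bounded in $C^{1,1/2}(\overline\Sigma)$. Since $V-\eo\in W^{1,2}(\Sigma)$, it follows that
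\begin{equation}\label{decay}
V\in C^1(\overline\Sigma),\qquad|V-\eo|+|\nabla V|\to0\quad\text{uniformly as }s\to-\infty .
\end{equation}

\section{Landau-de Gennes minimizers in the cross-section}

This section is devoted to Theorem \ref{thm:2d}. Its three claims are contained in Propositions \ref{prop:planar}, \ref{prop:zero} and \ref{prop:coercive}.

\subsection{From line fields to angles}
We give $\R P^2=\bbS^2/\{\pm1\}$ the round metric, so that closed curves of length less than $\pi$ are contractible.

\begin{lemma}\label{lem:phase}
Let $K\subset\R^2$ be compact. Let $n:\R^2\setminus K\to\R P^2$ be a locally Lipschitz map whose restriction to large circles is not contractible. For a path $\gamma$ in $\R^2\setminus K$, denote by $\len(\gamma)$ the length of $n\circ\gamma$. Then there exist $p\in K$ and a locally Lipschitz map $\vartheta:\R^2\setminus K\to\R/\pi\Z$ such that:
\begin{enumerate}
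\item[(i)] along any segment $\gamma$ in $\R^2\setminus K$, the increment of $\vartheta$ is at most $\len(\gamma)$ in absolute value;
\item[(ii)] along any closed curve in $\R^2\setminus K$, the increment of $\vartheta$ is $\pi$ times the number of clockwise turns around $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1.} We claim that there exists $p\in K$ such that $\len(\gamma)\geq\pi$ for every simple closed polygon $\gamma\subset\R^2\setminus K$ enclosing $p$.

Suppose not. By compactness, $K$ is covered by the interiors of finitely many simple closed polygons $\gamma_1,\dots,\gamma_N\subset\R^2\setminus K$ with $\len(\gamma_i)<\pi$. Their union is a finite plane graph. For a set $A$ of bounded faces of this graph, let $\partial A$ be the set of edges having a face of $A$ on exactly one side. It is a cycle modulo $2$ in $\R^2\setminus K$. Let $\len(A)$ be the sum of $\len$ over the edges of $\partial A$, and let
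\[
\epsilon(A):=n_*[\partial A]\in H_1(\R P^2;\Z_2)=\Z_2 .
\]
The function $\epsilon$ is additive on disjoint sets. Call $A$ \emph{short} if $\len(A)<\pi$. The cycle $\partial A$ is an edge-disjoint union of closed curves, so $\epsilon(A)=0$ when $A$ is short.

For any two sets of faces,
\begin{equation}\label{uncross}
\len(A\setminus B)+\len(B\setminus A)\leq\len(A)+\len(B).
\end{equation}
Indeed, $\mathbf 1_{A\setminus B}$ and $\mathbf 1_{B\setminus A}$ are the positive and negative parts of $\mathbf 1_A-\mathbf 1_B$. Across any edge, the absolute values of their jumps add up to that of the jump of $\mathbf 1_A-\mathbf 1_B$, and \eqref{uncross} follows.

Let $A_i$ be the short set formed by the faces inside $\gamma_i$. If $A_i\cap A_j\neq\emptyset$ with $i\neq j$, then by \eqref{uncross} one of the sets $A_i\setminus A_j$ and $A_j\setminus A_i$ is short, say the first. We replace $A_i$ by it. This keeps the union $A_*$ of the family unchanged and decreases $\sum_i\#A_i$. After finitely many steps, $A_*$ is a disjoint union of short sets, and so $\epsilon(A_*)=0$. On the other hand, $K$ is covered by the open faces of $A_*$. Thus $\partial A_*$ is homologous modulo $2$, in $\R^2\setminus K$, to a large circle. This gives $\epsilon(A_*)=1$, a contradiction.

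\smallskip
\emph{Step 2.} Let $\varphi$ be the polar angle around $p$, measured clockwise. Every closed polygonal path $\gamma$ in $\R^2\setminus K$ satisfies
\begin{equation}\label{systole}
\len(\gamma)\geq\frac12\Big|\int_\gamma d\varphi\Big| .
\end{equation}
Indeed, after adding vertices, $\gamma$ is a closed walk in a finite plane graph. It therefore splits into simple closed polygons and edges travelled back and forth. On each piece $\int d\varphi\in\{0,\pm2\pi\}$, and the pieces with a nonzero integral have $\len\geq\pi$ by Step 1.

In each connected component of $\R^2\setminus K$ fix a point $x_0$, and set
\[
\tau(x):=\inf_\gamma\Big\{\len(\gamma)-\frac12\int_\gamma d\varphi\Big\},
\]
where $\gamma$ runs over the polygonal paths from $x_0$ to $x$ in that component. Closing $\gamma$ with a fixed return path and using \eqref{systole}, we see that $\tau$ is finite. For a segment $[x,y]\subset\R^2\setminus K$, concatenation of paths gives
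\[
\Big|\tau(y)-\tau(x)+\frac12\int_{[x,y]}d\varphi\Big|\leq\len([x,y]).
\]
Hence $\vartheta:=\tau+\varphi/2$ modulo $\pi$ has the required properties.
\end{proof}

\subsection{The planar rearrangement}
Let $V\in\cA_g$ satisfy \eqref{decay}, and let $\mu_1\geq\mu_2\geq\mu_3$ be its eigenvalues, which are Lipschitz functions. We set
\[
K:=\{\mu_1=\mu_2\},\qquad\cB:=\Sigma\cap\{\mu_1>\mu_2>\mu_3\}.
\]
Then $K$ is a compact subset of $\Sigma$, and $\cB$ is open. On $\cB$ we denote by $m$ a unit eigenvector for $\mu_3$, which is locally of class $C^1$. The lower bound for $|\nabla V|$ used below refines one employed by Canevari \cite{Can}.

\begin{proposition}\label{prop:rearr}
There exists a Lipschitz planar map $V^\sharp\simeq(q^\sharp,Z^\sharp)$ in $\cA_g$ such that:
\begin{enumerate}
\item[(i)] $V^\sharp$ has the same eigenvalues as $V$, and $V^\sharp e_2=\mu_3e_2$; in particular $\{Z^\sharp=0\}=K$;
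\item[(ii)] $|\nabla V^\sharp|^2+2(\mu_2-\mu_3)^2|\nabla m|^2\mathbf 1_{\cB}\leq|\nabla V|^2$ a.e. in $\Sigma$;
\item[(iii)] for some $p\in K$, the degree of $Z^\sharp$ vanishes along every closed curve in $\Sigma\setminus K$ which does not wind around $p$.
\end{enumerate}
Consequently, for every $\lambda\geq0$,
\begin{equation}\label{gain}
E_\lambda(V^\sharp)+\int_{\cB}(\mu_2-\mu_3)^2|\nabla m|^2\,ds\,dz\leq E_\lambda(V).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the new angle.} The director $n:\overline\Sigma\setminus K\to\R P^2$ of $V$ is of class $C^1$. We extend it to $\R^2\setminus K$ by composing with the nearest point projection onto the convex set $\overline\Sigma$. For large $R$, consider the clockwise loop $\gamma_R:=\partial(\Sigma\cap\{s>-R\})$, which surrounds $K$. The director makes half a turn along $\gamma_R\cap\partial\Sigma$, and it stays close to $\pm e_3$ on the side $\{s=-R\}$. So $n\circ\gamma_R$ is not contractible, and Lemma \ref{lem:phase} provides $p$ and $\vartheta$. By Lemma \ref{lem:phase}(i), $|\nabla\vartheta|\leq|\nabla n|$ a.e. in $\Sigma\setminus K$.

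Applying Lemma \ref{lem:phase}(i) to short chords of $\partial\Sigma$, we also get $|\vartheta'|\leq\theta'$ a.e. along $\partial\Sigma$. Thus $\theta-\vartheta$ is nondecreasing along $\partial\Sigma$, for a continuous determination of $\vartheta$. By Lemma \ref{lem:phase}(ii), $\vartheta$ increases by $\pi$ along $\gamma_R$. By \eqref{decay}, its increment along the side $\{s=-R\}$ tends to zero as $R\to\infty$. Since $\theta$ increases by $\pi$ along $\partial\Sigma$, the function $\theta-\vartheta$ is constant. Adding a constant to $\vartheta$, we may assume that $\vartheta=\theta$ on $\partial\Sigma$.

\smallskip
\emph{Step 2: the new map.} We define
\[
q^\sharp:=-\frac{\sqrt6}2\mu_3,\qquad Z^\sharp:=\frac{\mu_1-\mu_2}{\sqrt2}\,e^{2i\vartheta}\ \text{ on }\overline\Sigma\setminus K,\qquad Z^\sharp:=0\ \text{ on }K .
\]
Then (i) follows from \eqref{eigen}, and (iii) from Lemma \ref{lem:phase}(ii). The map $V^\sharp$ is continuous, takes values in $\cN$, and equals $g$ on $\partial\Sigma$. It is locally Lipschitz outside $K$, where
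\begin{equation}\label{gradsharp}
|\nabla V^\sharp|^2=\sum_i|\nabla\mu_i|^2+2(\mu_1-\mu_2)^2|\nabla\vartheta|^2\leq\sum_i|\nabla\mu_i|^2+2(\mu_1-\mu_2)^2|\nabla n|^2 .
\end{equation}

On $\cB$, take a local orthonormal eigenframe $v_1=n$, $v_2$, $v_3=m$, and set $\omega_{ij}:=\nabla v_i\cdot v_j$. Then
\[
|\nabla V|^2=\sum_i|\nabla\mu_i|^2+2\sum_{i<j}(\mu_i-\mu_j)^2|\omega_{ij}|^2 ,
\]
while $|\nabla n|^2=|\omega_{12}|^2+|\omega_{13}|^2$ and $|\nabla m|^2=|\omega_{13}|^2+|\omega_{23}|^2$. Since $(\mu_1-\mu_3)^2\geq(\mu_1-\mu_2)^2+(\mu_2-\mu_3)^2$, claim (ii) holds a.e. on $\cB$.

On the set $\{\mu_1>\mu_2=\mu_3\}$, the map $V$ coincides with $\frac32\mu_1(n\otimes n-\frac13{\rm Id})$. The two gradients agree a.e. on this set, so $|\nabla V|^2$ equals the right-hand side of \eqref{gradsharp} there.

We have shown that $|\nabla V^\sharp|\leq\|\nabla V\|_\infty$ a.e. outside $K$. Since $Z^\sharp$ is continuous and vanishes on $K$, it follows that $V^\sharp$ is Lipschitz. Finally, $Z^\sharp=0$ and $q^\sharp=|V|$ on $K$, so $|\nabla V^\sharp|\leq|\nabla V|$ a.e. on $K$. This proves (ii), and $V^\sharp\in\cA_g$ by \eqref{poincare}. Inequality \eqref{gain} follows because $F$ depends only on the eigenvalues.
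\end{proof}

\subsection{Planarity and uniqueness of the defect}
In the rest of this section, $V$ is a minimizer of $E_\lambda$ over $\cA_g$. By \eqref{gain}, $V^\sharp$ is also a minimizer. In particular it is analytic and satisfies \eqref{decay}.

\begin{proposition}\label{prop:planar}
The set $\cB$ is not empty, and $V$ is planar. Writing $V\simeq(q,Z)$, we have $Ve_2=\mu_3e_2$ and $\inf_\Sigma q>0$.
\end{proposition}

\begin{proof}
Assume that $\cB=\emptyset$. Near $\partial\Sigma$ we have $\mu_1>\mu_2$, and thus $\mu_2=\mu_3$. So $V^\sharp=t\,\Pi(\nu)$ there, with $t>0$ and $\nu=\sin\vartheta\,e_1+\cos\vartheta\,e_3$. The right-hand side of \eqref{EL} for $V^\sharp$ commutes with the rotations around $\nu$, so it is a multiple of $\Pi(\nu)$. With $\nu^\perp:=\cos\vartheta\,e_1-\sin\vartheta\,e_3$, this gives
\[
0=\Delta V^\sharp:(\nu^\perp\otimes\nu^\perp-e_2\otimes e_2)=\sqrt6\,t\,|\nabla\vartheta|^2 .
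\]
Hence $\vartheta$ is locally constant near $\partial\Sigma$, which contradicts the boundary condition.

Let $D$ be a disc contained in $\cB$. By \eqref{gain} and minimality, $m$ is a constant vector $m_0$ in $D$. The identity $(Vm_0)\times m_0=0$ extends from $D$ to $\overline\Sigma$ by analyticity. So $m_0$ is an eigenvector of $\Pi(\nu)$ for every unit vector $\nu\perp e_2$, which forces $m_0=\pm e_2$. Thus $V$ is planar. Moreover $q=q^\sharp$ in $D$, and therefore in $\Sigma$ by analyticity. This means that $Ve_2=\mu_3e_2$.

By \eqref{eigen} we now have $|Z|\leq\sqrt3\,q$, so that $q\geq0$ and $|V|\leq2q$. In case (C) this gives $q\geq1/2$. In case (U) we have $\nabla F(0)=0$ by invariance, whence $|\Delta q|\leq C|V|\leq2Cq$. The strong maximum principle yields $q>0$. Since $q=1/2$ on $\partial\Sigma$ and $q\to1/2$ at infinity, we conclude that $\inf q>0$.
\end{proof}

\begin{proposition}\label{prop:zero}
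The function $Z$ has exactly one zero in $\overline\Sigma$, and $\nabla Z$ is invertible at this point.
\end{proposition}

\begin{proof}
\emph{Step 1.} Fix $\alpha\in\R$ and set $u:={\rm Re}(e^{-i\alpha}Z)$. On $\partial\Sigma$ we have $u=\frac{\sqrt3}2\cos(2\theta-\alpha)$, so $u$ takes both signs. We claim that $\{u>0\}$ and $\{u<0\}$ are connected in $\overline\Sigma$. Replacing $\alpha$ by $\alpha+\pi$, it suffices to consider the first set.

Suppose that a component $O$ of $\{u>0\}$ does not meet $\partial\Sigma$, and replace $Z$ by $Z-2ue^{i\alpha}\mathbf 1_O$. The new map is Lipschitz, and it has the same trace, the same eigenvalues and the same energy density as $V$. It is therefore a minimizer, and so it is analytic. It agrees with $V$ on the open set $\{u<0\}$ but not on $O$, a contradiction. Thus every component meets $\partial\Sigma$.

Now $2\theta$ runs monotonically from $0$ to $2\pi$. If $\cos\alpha\leq0$, then $\{u>0\}\cap\partial\Sigma$ is a single arc. If $\cos\alpha>0$, it consists of two unbounded arcs, which belong to the same component because $u>0$ for $s\ll0$ by \eqref{decay}. The claim follows.

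\smallskip
\emph{Step 2.} We show that every zero $p_0$ of $Z$ is nondegenerate. For $A\simeq(q,Z)$, the commutation property of $\nabla F$ shows that $\nabla F(A)$ is planar, and that its complex component is a real multiple of $Z$. This component vanishes for $Z=0$, so it is $O(|Z|)$. Hence \eqref{EL} gives $\Delta Z=kZ$ with $k$ real and bounded, and so $\Delta u=ku$.

If $\nabla Z(p_0)$ is not invertible, we can choose $\alpha$ such that $u(p_0)=0$ and $\nabla u(p_0)=0$. The leading term in the Taylor expansion of the nonzero analytic function $u$ is then a harmonic polynomial of degree at least two. So there are four short segments issuing from $p_0$, in cyclic order, on which $u$ has the signs $+,-,+,-$. By Step 1, the first and the third can be completed to a Jordan curve in $\{u>0\}\cup\{p_0\}$. This curve separates the second segment from the fourth, which contradicts the connectedness of $\{u<0\}$.

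\smallskip
\emph{Step 3.} Step 2 applies to every minimizer, and in particular to $V^\sharp$. Therefore $K=\{Z^\sharp=0\}$ is finite, and $Z^\sharp$ has local degree $\pm1$ at each point of $K$. By Proposition \ref{prop:rearr}(iii), this local degree is zero at every point other than $p$. Hence $\{Z=0\}=K=\{p\}$.
\end{proof}

\subsection{Stability under transverse variations}
For $b\in W^{1,2}_0(\Sigma;\cP^\perp)$ we set
\[
\mathcal I_V(b):=\int_\Sigma|\nabla b|^2-\iota|\nabla V|^2|b|^2+\lambda\cH_V(b,b)\,ds\,dz .
\]

\begin{proposition}\label{prop:coercive}
There exists $\kappa_V>0$ such that $\mathcal I_V(b)\geq\kappa_V\|b\|^2_{W^{1,2}(\Sigma)}$ for all $b\in W^{1,2}_0(\Sigma;\cP^\perp)$.
\end{proposition}

\begin{proof}
Let $b\in C^\infty_c(\Sigma;\cP^\perp)$ and $V_t:=\Psi(V,tb)$. By \eqref{gradPsi} and \eqref{FPsi},
\[
E_\lambda(V_t)=E_\lambda(V)+\frac{t^2}2\mathcal I_V(b)+O(t^4).
\]
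Fix a disc $D$ with $\overline D\subset\cB$. For small $t$ the eigenvalues of $V_t$ are distinct on $\overline D$. The eigenvector for the smallest one is $e_2+t\xi+O(t^2)$ in $C^1(\overline D)$, where $\xi\perp e_2$ is determined by
\begin{equation}\label{xi}
(V-\mu_3{\rm Id})\,\xi=-be_2 .
\end{equation}
We apply \eqref{gain} to $V_t$, and we use $E_\lambda(V_t^\sharp)\geq E_\lambda(V)$. Letting $t\to0$, we obtain
\begin{equation}\label{lowerI}
\mathcal I_V(b)\geq2\int_D(\mu_2-\mu_3)^2|\nabla\xi|^2\,ds\,dz .
\end{equation}
By density, \eqref{lowerI} holds for all $b\in W^{1,2}_0(\Sigma;\cP^\perp)$.

Suppose that $\mathcal I_V(b)=0$. Then $b$ minimizes $\mathcal I_V$, so it solves a linear elliptic system with analytic coefficients, and it is analytic in $\Sigma$. By \eqref{lowerI}, $\xi$ is a constant vector $\xi_0\perp e_2$ in $D$. The function $\mu_3=Ve_2\cdot e_2$ is analytic, so \eqref{xi} holds with $\xi=\xi_0$ in all of $\Sigma$. Taking traces, we find $(\nu\cdot\xi_0)\nu=0$ for every unit vector $\nu\perp e_2$. Thus $\xi_0=0$ and $b=0$. This shows that $\mathcal I_V$ is positive definite.

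Finally, $\int_\Sigma|\nabla b|^2+\lambda\cH_{\eo}(b,b)$ is the square of an equivalent norm on $W^{1,2}_0(\Sigma;\cP^\perp)$, by Poincar\'e's inequality. Its difference with $\mathcal I_V$ is a zeroth order form whose coefficients tend to zero at infinity, by \eqref{decay}. This difference is therefore weakly sequentially continuous, and positive definiteness implies coercivity.
\end{proof}

\section{Asymptotic behaviour in wide droplets}

From now on $\Sigma$, $F$ and $\Lambda$ are fixed, and $\lambda\in[0,\Lambda]$. The constants $C$ and $c$, and the meaning of ``$\ell$ large'', depend only on $\Sigma$, $F$ and $\Lambda$. In this section we prove that all the meridian sections of a minimizer are close to two-dimensional minimizers.

\subsection{A priori energy bounds}
We set $\mathfrak e_\lambda:=\min_{\cA_g}E_\lambda$ and
\[
\mathfrak e_{\lambda,\ell}:=\inf\Big\{\int_{\Sigma_\ell}G_\lambda(V)\frac r\ell\,ds\,dz:\ V\in\cA_g,\ V=\eo\text{ for }s\leq-\ell/2\Big\}.
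\]
Testing with $V_0$ gives $\mathfrak e_{\lambda,\ell}\leq C$ for $\ell$ large. By \eqref{decay}, a minimizer of $E_\lambda$ can be cut off to $\eo$ far to the left at an arbitrarily small cost. Since $r\leq\ell$, it follows that
\begin{equation}\label{limsup}
\limsup_{n\to\infty}\mathfrak e_{\lambda_n,\ell_n}\leq\mathfrak e_\lambda\qquad\text{whenever }\ell_n\to\infty\text{ and }\lambda_n\to\lambda .
\end{equation}

\begin{lemma}\label{lem:bounds}
Let $\ell$ be large, and let $Q$ minimize $\cE_\lambda$ over $\cA(\Omega_\ell)$. Denote by $T(t)$ the energy of $Q$ in $\{r<t\}$. Then
\begin{equation}\label{expdecay}
T(t)\leq C\ell\,e^{-c(\ell-t)}\qquad\text{for }2\leq t\leq\ell-s_0 .
\end{equation}
Moreover, there exists a Lipschitz map $Q^*\in\cA(\Omega_\ell)$, with $|Q^*|\leq M$, such that $Q^*=\eo$ for $r\leq\ell/2$, $Q^*=Q$ for $r\geq\ell/2+2$, and
\begin{equation}\label{excess0}
\cE_\lambda(Q^*)\leq2\pi\ell\,\mathfrak e_{\lambda,\ell}+\frac C\ell .
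\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $V$ be an almost minimizer for $\mathfrak e_{\lambda,\ell}$. It equals $\eo$ where $r\leq\ell/2$, so $\|\nabla V\|_{L^2}\leq C$. By \eqref{poincare},
\[
\int_{\Sigma_\ell}\frac{|JV|^2}r\,ds\,dz\leq\frac8\ell\int_\Sigma|V-\eo|^2\,ds\,dz\leq\frac C\ell .
\]
Using the equivariant extension of $V$ as a competitor, we obtain from \eqref{energyframe} that
\begin{equation}\label{upper}
\cE_\lambda(Q)\leq2\pi\ell\,\mathfrak e_{\lambda,\ell}+\frac C\ell\leq C\ell .
\end{equation}

\emph{Step 2.} For $t\in(2,\ell-s_0)$, define on $\{r\leq t\}$ the Lipschitz map
\[
v(r,\phi,z):=\eo+(r-t+1)_+\big(Q(t,\phi,z)-\eo\big).
\]
Since $Q=\eo$ for $z=\pm h$, Poincar\'e's inequality in $z$ gives $\int|\nabla v|^2\leq CT'(t)$.

In case (U) we set $v^*:=v$. In case (C) we use the averaging device of \cite{HL}. For $y\in\cS_0$ with $|y|<1/2$, let $\pi_y(w)$ be the point where the ray from $y$ through $w$ meets $\bbS^4$. The map $\pi_y$ fixes $\bbS^4$, and $|D\pi_y(w)|\leq C/|w-y|$ for $|w|\leq1$. The image of $v$ is a compact null set in $\cS_0$, and $\int_{\{|y|<1/2\}}|w-y|^{-2}\,dy\leq C$. By Fubini's theorem we can choose $y$ such that $v^*:=\pi_y\circ v$ is Lipschitz and $\int|\nabla v^*|^2\leq CT'(t)$.

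In both cases $|v^*|\leq M$ and $F(v^*)\leq C|v^*-\eo|^2$. By Poincar\'e's inequality again, the energy of $v^*$ is at most $CT'(t)$. Let $Q^t$ be the map equal to $v^*$ for $r\leq t$ and to $Q$ for $r\geq t$. It belongs to $\cA(\Omega_\ell)$, so the minimality of $Q$ gives $T(t)\leq CT'(t)$. Together with \eqref{upper}, this proves \eqref{expdecay}.

By \eqref{expdecay}, there exists $t\in(\ell/2+1,\ell/2+2)$ such that $T'(t)\leq T(\ell/2+2)\leq C/\ell$. The map $Q^*:=Q^t$ then satisfies \eqref{excess0}.
\end{proof}

\subsection{Convergence of the meridian sections}

\begin{proposition}\label{prop:conv}
Let $\ell_n\to\infty$, $\lambda_n\to\lambda$ and $\phi_n\in\R$. Let $Q_n$ minimize $\cE_{\lambda_n}$ over $\cA(\Omega_{\ell_n})$, and let $U_n$ be given by \eqref{frame}. There exist a subsequence and a minimizer $V$ of $E_\lambda$ over $\cA_g$ such that
\begin{equation}\label{C1conv}
\|U_n(\cdot,\phi_n)-V\|_{C^1(\overline{\Sigma_{\ell_n}})}\to0 .
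\end{equation}
Moreover,
\begin{equation}\label{inner}
\sup_{\Omega_{\ell_n}\cap\{r\leq3\ell_n/4\}}\big(|Q_n-\eo|+|\nabla Q_n|\big)\to0 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1.} Rotating $Q_n$, we may assume that $\phi_n=0$. Let $U_n^*$ correspond to $Q_n^*$ through \eqref{frame}, and set $Y_n(s,z,y):=U_n^*(s,z,y/\ell_n)$. By \eqref{energyframe} and \eqref{excess0},
\begin{multline}\label{excess}
\int_{-\pi\ell_n}^{\pi\ell_n}\Big[\int_{\Sigma_{\ell_n}}G_{\lambda_n}(Y_n)\frac r{\ell_n}\,ds\,dz-\mathfrak e_{\lambda_n,\ell_n}\Big]dy\\
+\int_{-\pi\ell_n}^{\pi\ell_n}\!\int_{\Sigma_{\ell_n}}\frac{\ell_n}{2r}\Big|\partial_yY_n+\frac{JY_n}{\ell_n}\Big|^2ds\,dz\,dy\leq\frac C{\ell_n}.
\end{multline}
The bracket is nonnegative for every $y$, because $Y_n(\cdot,y)$, extended by $\eo$, is a competitor for $\mathfrak e_{\lambda_n,\ell_n}$. We may therefore restrict both integrals to $|y|<1$. By \eqref{limsup},
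\begin{equation}\label{total}
\limsup_{n\to\infty}\int_{-1}^1\int_{\Sigma_{\ell_n}}G_{\lambda_n}(Y_n)\frac r{\ell_n}\,ds\,dz\,dy\leq2\mathfrak e_\lambda ,
\end{equation}
and $\partial_yY_n\to0$ in $L^2$ on bounded subsets of $\Sigma\times(-1,1)$.

A subsequence of $Y_n$ thus converges weakly in $W^{1,2}$ on such subsets. The limit $V$ is independent of $y$ and has trace $g$. By lower semicontinuity and \eqref{total}, $E_\lambda(V)\leq\mathfrak e_\lambda$. So $V$ belongs to $\cA_g$ and is a minimizer. For a measurable set $O\subset\Sigma$, we combine \eqref{total} with lower semicontinuity on $\Sigma\setminus O$, and we get
\begin{equation}\label{noloss}
\limsup_{n\to\infty}\int_{-1}^1\int_{O\cap\Sigma_{\ell_n}}G_{\lambda_n}(Y_n)\frac r{\ell_n}\,ds\,dz\,dy\leq2\int_OG_\lambda(V)\,ds\,dz .
\end{equation}

\emph{Step 2.} Let $(s_n,z_n)\in\overline{\Sigma_{\ell_n}}$ be arbitrary, and set $r_n:=\ell_n+s_n$ and $x_n:=(r_n,0,z_n)$. Let $\varrho\leq\min\{\varrho_0,1/4\}$. If $r_n\geq3\ell_n/4$ and $n$ is large, then $Q_n=Q_n^*$ and $|y|<1$ on $B_\varrho(x_n)$. With $D_n\subset\Sigma$ the set of points within distance $\varrho$ of $(s_n,z_n)$, inequality \eqref{excess} gives
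\begin{equation}\label{ball}
\int_{\Omega_{\ell_n}\cap B_\varrho(x_n)}|\nabla Q_n|^2\,dx\leq2\int_{-1}^1\int_{D_n}G_{\lambda_n}(Y_n)\frac r{\ell_n}\,ds\,dz\,dy+\frac C{\ell_n}.
\end{equation}
Up to a further subsequence, one of the following two cases occurs.

\emph{Case 1: $(s_n,z_n)$ converges.} The function $G_\lambda(V)$ is bounded. By \eqref{noloss} and \eqref{ball}, the upper limit of the left-hand side of \eqref{ball} is at most $C_V\varrho^2$. For $\varrho$ small, Proposition \ref{prop:reg}(ii) then bounds $Q_n$ in $C^{1,1/2}$ on a neighborhood of $x_n$ of fixed size. Hence $Y_n\to V$ in $C^1$ near the limit of $(s_n,z_n,0)$.

\emph{Case 2: $s_n\to-\infty$.} The energy of $Q_n$ in $B_\varrho(x_n)$ tends to zero. For $r_n\leq3\ell_n/4$ this follows from \eqref{expdecay}. For $r_n\geq3\ell_n/4$ it follows from \eqref{ball} and \eqref{noloss}, with $O=\Sigma\cap\{s<-R\}$ and $R$ arbitrarily large. By Proposition \ref{prop:reg}(ii) and interpolation, $\nabla Q_n(x_n)\to0$. This holds for any choice of $z_n\in[-h,h]$. Integrating from the top side, we also get $Q_n(x_n)\to\eo$.

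In view of \eqref{decay}, in both cases $|U_n-V|+|\nabla U_n-\nabla V|$ tends to zero at $(s_n,z_n,0)$. This proves \eqref{C1conv}. Since the angles $\phi_n$ were arbitrary, Case 2 also proves \eqref{inner}.
\end{proof}

\section{Axial symmetry and the disclination ring}

In the next two subsections, $\ell$ is large and $Q$ is a minimizer of $\cE_\lambda$ over $\cA(\Omega_\ell)$. We measure its asymmetry by
\[
\delta:=\|Q-\widehat Q\|_{L^2(\Omega_\ell)} .
\]
By \eqref{inner}, there exists $\eta_\ell$, independent of $Q$ and $\lambda$ and tending to zero as $\ell\to\infty$, such that
\begin{equation}\label{small}
|Q-\eo|+|\nabla Q|\leq\eta_\ell\qquad\text{in }\{r\leq3\ell/4\}.
\end{equation}
The same bound holds for $R\cdot Q$ with $R\in\On(2)$, and hence for $\widehat Q$.

\subsection{Removing the asymmetry near the axis}

\begin{lemma}\label{lem:agmon}
For $\ell$ large, $\|Q-\widehat Q\|_{W^{1,2}(\Omega_\ell\cap\{r<\ell/2\})}\leq Ce^{-c\ell}\delta$.
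\end{lemma}

\begin{proof}
Let $R\in\On(2)$ and $w:=Q-R\cdot Q$. Then $w=0$ on $\partial\Omega_\ell$ and $\|w\|_{L^2}\leq2\delta$. Both $Q$ and $R\cdot Q$ solve \eqref{EL}. Using \eqref{small} and $D^2F(\eo)\geq0$, we obtain
\[
-\Delta w:w\leq C\eta_\ell\big(|w|^2+|\nabla w|^2\big)\qquad\text{in }\{r<3\ell/4\}.
\]
Let $\zeta=\zeta(r)$ be a Lipschitz function vanishing for $r\geq3\ell/4$. We multiply by $\zeta^2$ and integrate by parts. By Poincar\'e's inequality in $z$, $\int\zeta^2|w|^2\leq4h^2\int\zeta^2|\nabla w|^2$. So for $\ell$ large the terms containing $\eta_\ell$ can be absorbed, and
\[
\int_{\Omega_\ell}\zeta^2\big(|w|^2+|\nabla w|^2\big)\,dx\leq C_1\int_{\Omega_\ell}|\zeta'|^2|w|^2\,dx ,
\]
with $C_1$ independent of $\zeta$ and $\ell$. Choose $\zeta:=(e^{c_1(3\ell/4-r)}-1)_+$ with $4C_1c_1^2=1$. Then $C_1|\zeta'|^2\leq\frac12\zeta^2+\frac12$, so the left-hand side is at most $\|w\|_{L^2}^2\leq4\delta^2$. Since $\zeta\geq e^{c_1\ell/4}-1$ for $r\leq\ell/2$, the conclusion follows by averaging over $R$.
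\end{proof}

Let $\chi(r):=\min\{1,(r-\ell/4)_+\}$ and $P:=\widehat Q+\chi\,(Q-\widehat Q)$. We define
\[
\widetilde Q:=P/|P|\quad\text{in case (C)},\qquad\widetilde Q:=P\quad\text{in case (U)}.
\]
By \eqref{small}, $\widetilde Q$ is a well defined Lipschitz map in $\cA(\Omega_\ell)$. It is $\On(2)$-equivariant for $r\leq\ell/4$, it equals $Q$ for $r\geq\ell/4+1$, and $\|\widetilde Q-Q\|_{W^{1,\infty}}\leq C\eta_\ell$.

\begin{lemma}\label{lem:cost}
For $\ell$ large,
\[
\|\widetilde Q-Q\|_{W^{1,2}(\Omega_\ell)}\leq Ce^{-c\ell}\delta\qquad\text{and}\qquad\cE_\lambda(\widetilde Q)-\cE_\lambda(Q)\leq Ce^{-2c\ell}\delta^2 .
\]
\end{lemma}

\begin{proof}
Set $v:=\widetilde Q-Q$. By \eqref{small} we have $\|v\|_{W^{1,2}}\leq C\|P-Q\|_{W^{1,2}}$, and the first estimate follows from Lemma \ref{lem:agmon}. We test \eqref{EL} with $v$, recalling that $Q:v=-\frac12|v|^2$ in case (C). This gives
\begin{multline*}
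\cE_\lambda(\widetilde Q)-\cE_\lambda(Q)=\int_{\Omega_\ell}\frac12|\nabla v|^2-\frac\iota2|\nabla Q|^2|v|^2\,dx\\
+\lambda\int_{\Omega_\ell}F(Q+v)-F(Q)-\nabla F(Q):v\,dx\leq C\|v\|^2_{W^{1,2}} .\qedhere
\end{multline*}
\end{proof}

\subsection{Comparison with the meridian sections}
Let $\widetilde U$ correspond to $\widetilde Q$ through \eqref{frame}. By Propositions \ref{prop:conv} and \ref{prop:planar}, $\widetilde U$ is uniformly close to $\cP$ when $\ell$ is large. We can therefore write $\widetilde U=\Psi(A,b)$ with Lipschitz maps $A$ and $b$. On $\partial\Sigma$ we have $A=g$ and $b=0$. For $r\leq\ell/4$ we have $b=0$ and $\partial_\phi\widetilde U=0$.

\begin{lemma}\label{lem:slice}
There exists $\kappa>0$, depending only on $\Sigma$, $F$ and $\Lambda$, such that for $\ell$ large and every $\phi$,
\[
\int_{\Sigma_\ell}\big(G_\lambda(\widetilde U)-G_\lambda(A)\big)\,r\,ds\,dz\geq\kappa\int_{\Sigma_\ell}|b|^2\,r\,ds\,dz .
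\]
\end{lemma}

\begin{proof}
Otherwise there are $\ell_n\to\infty$, $\lambda_n\to\lambda$, minimizers $Q_n$ and angles $\phi_n$ for which the inequality fails with $\kappa=1/n$. We omit $\phi_n$ from the notation. By Proposition \ref{prop:conv}, along a subsequence $\|\widetilde U_n-V\|_{W^{1,\infty}(\Sigma_{\ell_n})}\to0$ for a minimizer $V$ of $E_\lambda$. Since $V$ is planar, $A_n-V$ and $b_n$ tend to zero in the same norm. By \eqref{gradPsi} and \eqref{FPsi},
\[
G_{\lambda_n}(\widetilde U_n)-G_{\lambda_n}(A_n)\geq\frac12\Big(|\nabla b_n|^2-\iota|\nabla V|^2|b_n|^2+\lambda\cH_V(b_n,b_n)\Big)-o(1)|b_n|^2 ,
\]
uniformly in $\Sigma_{\ell_n}$. The map $B_n:=\sqrt r\,b_n$, extended by zero, belongs to $W^{1,2}_0(\Sigma;\cP^\perp)$ and vanishes for $r\leq\ell_n/4$. An integration by parts gives
\[
\int_{\Sigma_{\ell_n}}|\nabla b_n|^2\,r\,ds\,dz=\int_{\Sigma_{\ell_n}}|\nabla B_n|^2-\frac{|B_n|^2}{4r^2}\,ds\,dz .
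\]
By Proposition \ref{prop:coercive}, we conclude that
\[
\int_{\Sigma_{\ell_n}}\big(G_{\lambda_n}(\widetilde U_n)-G_{\lambda_n}(A_n)\big)\,r\,ds\,dz\geq\Big(\frac{\kappa_V}2-o(1)\Big)\int_{\Sigma_{\ell_n}}|b_n|^2\,r\,ds\,dz .
\]
This is a contradiction for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: proof of (i).} For each $\phi$, let $Q^\phi$ be the equivariant extension of $A(\cdot,\phi)$. It coincides with $\widetilde Q$ for $r\leq\ell/4$, and it belongs to $\cA(\Omega_\ell)$. By the minimality of $Q$,
\[
2\pi\int_{\Sigma_\ell}\Big(G_\lambda(A)+\frac{|JA|^2}{2r^2}\Big)\,r\,ds\,dz=\cE_\lambda(Q^\phi)\geq\cE_\lambda(Q)\qquad\text{for every }\phi .
\]
We insert Lemmas \ref{lem:azim} and \ref{lem:slice} in formula \eqref{energyframe} for $\widetilde Q$, and we obtain
\[
\cE_\lambda(\widetilde Q)\geq\cE_\lambda(Q)+\int_0^{2\pi}\!\!\int_{\Sigma_\ell}\Big(\Big(\kappa-\frac{16}{r^2}\Big)|b|^2+\frac{|\partial_\phi\widetilde U|^2}{4r^2}\Big)\,r\,ds\,dz\,d\phi .
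\]
Recall that $r\leq\ell$, and that $b=0$ for $r\leq\ell/4$. For $\ell$ large we have $\kappa-256/\ell^2\geq1/(4\ell^2)$. Denoting by $\widetilde\delta$ the $L^2$ distance from $\widetilde Q$ to the space of $\On(2)$-equivariant maps, we deduce from \eqref{wirtinger} that
\[
\cE_\lambda(\widetilde Q)-\cE_\lambda(Q)\geq\frac{\widetilde\delta^2}{4\ell^2}.
\]
By Lemma \ref{lem:cost}, $\widetilde\delta\geq\delta-\|\widetilde Q-Q\|_{L^2}\geq\delta/2$ for $\ell$ large, and then
\[
\frac{\delta^2}{16\ell^2}\leq Ce^{-2c\ell}\delta^2 .
\]
Hence $\delta=0$ for $\ell$ large, which is claim (i).

\smallskip
\emph{Step 2: proof of (ii).} By (i), the sections of $Q$ are all equal to one planar map. Suppose that (ii) fails with $d=n$ for minimizers $Q_n$, with $\ell_n\to\infty$ and $\lambda_n\to\lambda$. Write their sections as $U_n\simeq(q_n,Z_n)$. By Proposition \ref{prop:conv}, a subsequence converges as in \eqref{C1conv} to a minimizer $V\simeq(q,Z)$ of $E_\lambda$.

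Proposition \ref{prop:planar} gives $q_n>0$ for large $n$. So $Q_n$ does not vanish, and its largest eigenvalue is the first one in \eqref{eigen}. This eigenvalue is double exactly where $Z_n=0$. Elsewhere the director lies in the meridian plane and makes the angle $\frac12\arg Z_n$ with the vertical.

By Proposition \ref{prop:zero} and \eqref{decay}, $Z$ has a single zero $p\in\Sigma$, which is nondegenerate, and $|Z|$ is bounded below outside any neighborhood of $p$. By the $C^1$ convergence, for large $n$ the function $Z_n$ also has a single zero $p_n$, which is nondegenerate, and $p_n\to p$. Along a clockwise loop around $p_n$ the angle $\frac12\arg Z_n$ increases by $\pi$, as it does along $\partial\Sigma$. This means that the director makes half a turn clockwise, so the index is $+1/2$. Thus (ii) holds for $Q_n$ with $n$ large, a contradiction.

\smallskip
\emph{Step 3: proof of (iii).} On the axis, $Q$ is a multiple of $\eo$ by (i), and this multiple is positive by \eqref{small}. Hence $\widetilde\beta\circ Q=1$ on the axis, as it is on $\partial\Omega_\ell$. Let now $(q,Z)$ be the section of $Q$. By \eqref{eigen},
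\[
\widetilde\beta\circ Q=-\cos\Big(3\arctan\frac{|Z|}q\Big).
\]
By Step 2, $Z/q$ is a diffeomorphism near its zero. For $t$ close to $-1$, the set $\{\widetilde\beta\circ Q\leq t\}$ lies in an arbitrarily small neighborhood of $\Gamma$. Its section is therefore the preimage of a small closed disc under this diffeomorphism, and (iii) follows.
\end{proof}

\subsection{Breaking of the mirror symmetry}

\begin{proof}[Proof of Theorem \ref{thm:mirror}]
Let $\Sigma$ be the profile of $\mathfrak C^h_{\ell,\rho}$, and let $\lambda=\rho^{-2}$. Let $V\simeq(q,Z)$ be any minimizer of $E_\lambda$ over $\cA_g$, and let $p=(s_p,z_p)$ be the zero of $Z$. By Step 2 of the previous proof, it suffices to show that $|z_p|>h/2$ when $\rho$ is small. In this proof the constants depend only on $h$ and $F$. We set $p_\pm:=(0,\pm h)$. Outside the discs $B_{2\rho}(p_\pm)$, the set $\Sigma$ coincides with the half strip.

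\smallskip
\emph{Step 1: upper bound.} On the half strip, choose a real function $\vartheta_0$, independent of $\rho$ and locally Lipschitz away from $p_\pm$, with the following properties. It equals $\pi/2$ on the vertical side. It vanishes on the horizontal sides and for $s\leq-2h$. Near $p_\pm$, it is the polar angle around $p_\pm$, measured from the horizontal side.

Outside $B_{2\rho}(p_\pm)$ we take the competitor $\Pi(\sin\vartheta_0\,e_1+\cos\vartheta_0\,e_3)$, whose energy density is $\frac32|\nabla\vartheta_0|^2$. After rescaling by $\rho$, the two remaining pieces of $\Sigma$ and their boundary values do not depend on $\rho$. We fill them with fixed Lipschitz maps into $\cN$. Since $\lambda\rho^2=1$, this costs a bounded amount of energy. Therefore
\begin{equation}\label{mirrorup}
E_\lambda(V)\leq2\cdot\frac32\cdot\frac\pi2\log\frac1\rho+C=\frac{3\pi}2\log\frac1\rho+C .
\end{equation}

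\emph{Step 2: lower bound.} Assume that $|z_p|\leq h/2$. Then the discs of radius $h/4$ centered at $p$, $p_+$ and $p_-$ are disjoint. Let $\gamma$ be the intersection of $\Sigma$ with a circle of radius $\varrho\in(N\rho,h/4)$ centered at one of these three points, where $N\geq2$ will be chosen. We claim that
\begin{equation}\label{arc}
\int_\gamma G_\lambda(V)\geq\frac{9\pi}{16\varrho}.
\end{equation}

Suppose first that $|Z|\geq3/4$ on $\gamma$. If the center is $p_\pm$, then $\gamma$ has length $\pi\varrho/2$, and $Z$ takes opposite values at its ends. So $\arg Z$ varies by at least $\pi$. If the center is $p$, then $\gamma$ has length at most $2\pi\varrho$. It is either closed, or closed up by a piece of the vertical side on which $Z$ is constant. By Proposition \ref{prop:zero}, $\arg Z$ varies by at least $2\pi$. In both cases the Cauchy-Schwarz inequality gives
\[
\int_\gamma G_\lambda(V)\geq\frac12\cdot\frac9{16}\cdot\frac{2\pi}\varrho ,
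\]
which is \eqref{arc}.

Suppose now that $|Z|<3/4$ at some point of $\gamma$. By Proposition \ref{prop:planar}, $|Z|=(\mu_1-\mu_2)/\sqrt2$. This is a $1$-Lipschitz function of $V$, equal to $\sqrt3/2$ on $\mathcal Q_{\min}$. So ${\rm dist}(V,\mathcal Q_{\min})>1/10$ at that point. Consider a subarc of length $\rho$ containing it. On this subarc, either ${\rm dist}(V,\mathcal Q_{\min})\geq1/20$, and then $F(V)\geq c$, or $V$ varies by at least $1/20$. In both cases $\int_\gamma G_\lambda(V)\geq c/\rho\geq cN/\varrho$. This gives \eqref{arc} once $N$ is fixed large enough.

Integrating \eqref{arc} in $\varrho$ and summing over the three centers, we find
\[
E_\lambda(V)\geq\frac{27\pi}{16}\log\frac1\rho-C .
\]
Since $27/16>3/2$, this contradicts \eqref{mirrorup} for $\rho$ small. Hence $|z_p|>h/2$.

Finally, the mirror image of a minimizer over $\cA(\mathfrak C^h_{\ell,\rho})$ is again a minimizer. Its unique ring lies on the other side of the midplane, so the two minimizers are different.
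\end{proof}

\end{document}
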